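# Sorting with lg n! + O(n^{1−ε}) comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant ε > 0 such that n keys can be sorted deterministically with at most lg n! + O(n^{1−ε}) comparisons in the worst case. The main step shows that the rounding loss of binary search can be amortized away, up to a polynomially small term, by comparing the search keys with one another.

## 1. Introduction

Write lg = log₂, and let S(n) be the minimum worst-case number of comparisons needed to sort n keys. The information-theoretic lower bound is lg n! = n lg n − (1.4426…)n + O(log n), and it also holds on average. How closely it can be approached is a classical question [5, §5.3.1].

**Previous results.**

- MergeInsertion, due to Ford and Johnson [3], exceeds lg n! by at most 0.114n + O(log n) comparisons in the worst case. Manacher [6] showed that it is not optimal.
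- Edelkamp, Weiß and Wild [2] and Iwama and Teruyama [4] reduced the average-case excess to 0.0321n + o(n). The former achieve this with an internal O(n log n)-time algorithm and raise the problem of closing the gap.
- The best bound I know of is Sergeev's theorem S(n) = lg n! + o(n) [8]. Its remainder is smaller than n by a power of log n.

We obtain a power saving.

**Theorem 1.** There is an absolute constant ε > 0 such that

$$S(n)\le \lg n!+O(n^{1-\varepsilon}).$$

The same bound follows for the average-case and randomized complexities. For every η > 0, it is attained, with some ε = ε(η) > 0, by a uniform algorithm running in time O(n^{1+η}) (Section 7). The exponent given by the proof is very small, and the algorithm is not meant to be practical.

Locating one key among L buckets requires ⌈lg L⌉ comparisons. Theorem 1 follows because the ceiling disappears when many keys are located together.

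**Theorem 2 (batched search).** There is an absolute constant c ∈ (0,1) with the following property. Given L−1 sorted pivots and K further keys, one can determine which of the L buckets contains each key using at most

$$K\bigl(\lg L+O(L^{-c})\bigr)+O(L^4\sqrt K)$$

comparisons in the worst case.

**Method.** We keep stocks of partly located keys and price each interval according to its stock. It suffices to show that, whatever the prices are, some group of keys can be processed at a profit. If this fails, we examine the most overpriced interval and reach a contradiction in three steps.

1. A comparison between keys in concentric intervals can produce an interval whose length is a power of two. So a positive fraction of all subintervals are cheap.
2. Comparing many keys with one key in a narrow interval makes cheapness robust under perturbations of the endpoints.
3. A large tournament sends a positive fraction of its keys into robustly cheap intervals, at negligible cost.

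Arranging for searches on ranges of size 2^j is the idea behind MergeInsertion [3]. Joint insertion of several keys is used in [4, 8]. Stocks of partial orders recall the mass production of [7], and our quadratic potential is the one familiar from Blackwell's approachability theorem [1]. The proofs below are self-contained.

## 2. Reduction to a statement about prices

### Theorem 2 implies Theorem 1

Fix 0 < α ≤ 1/20. Suppose t keys are already sorted, with t larger than a suitable constant. Take a batch of K = ⌈√t⌉ new keys, or all remaining keys if there are fewer. Choose j with t^{1−α} ≤ 2^j < 2t^{1−α}, and put U = 2^j − K.

Use every U-th sorted key as a pivot. This gives L = ⌊t/U⌋ + 1 = Θ(t^α) buckets, each with at most U insertion positions. Locate the batch by Theorem 2, then insert its keys one at a time by binary search within their buckets. No bucket ever has more than U + K = 2^j positions, so each insertion costs at most j comparisons.

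Since lg L + j ≤ lg t + O(t^{−α}), the batch costs at most

$$K\lg t+O(t^{1/2-\alpha c}+t^{4\alpha+1/4})=K\lg t+O(t^{1/2-\alpha c}).$$

The terms K lg t sum to at most lg n!. There are O(√T) batches with t ∈ [T,2T], so the errors sum to O(n^{1−αc}). ∎

### Strategies and prices

Give a key in bucket i the *value* i − ½ ∈ [0,L]. A *cell* is an interval [u,v] ⊆ [0,L] with integers u < v. We must confine each value to a unit cell.

A *query* compares two real unknowns, or one unknown with a real threshold. Its answer is "≤" or "≥", and either is allowed in case of equality. A query about the values of keys costs at most one key comparison.

A *strategy* for a region P ⊆ [0,L]^d is a finite tree of queries with cells J₁,…,J_d at each leaf. Every point of P consistent with the answers leading to that leaf must lie in J₁×⋯×J_d. Given a real *price* f(J) for every cell, define

$$F(P)=\min_{\text{strategies}}\ \max_{\text{leaves}}\Bigl(\text{depth}+\sum_{i=1}^d f(J_i)\Bigr).$$

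**Proposition 3.** The following holds for all sufficiently small c > 0 and all L ≥ 2. If f vanishes on unit cells and f([0,L]) ≥ lg L + L^{−c}/c, then there are non-unit cells I₁,…,I_d, with d ≤ L and repetitions allowed, such that

$$F(I_1\times\dots\times I_d)\le \sum_i f(I_i)-1/L .$$

### Proposition 3 implies Theorem 2

Put N = 4L³. Let λ be lg L + L^{−c}/c rounded up to a multiple of 1/N, and let B = ⌈√(2NλK)⌉ + L. Call a cell *ordinary* if it is neither a unit cell nor [0,L].

Each cell holds a stock of items whose values are known to lie in it. Initially [0,L] holds the K keys, and each ordinary cell holds B *dummies*, which are known half-integers. A query involving a dummy also costs at most one key comparison.

Let n_* be the size of the stock of [0,L], and let B + n_I be that of an ordinary cell I. Set f([0,L]) = λ, set f(I) = n_I/N on ordinary cells, and set f = 0 on unit cells. Define

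$$\Phi=\lambda n_*+\frac1{2N}\sum_{I\text{ ordinary}}n_I^2 .$$

While n_* ≥ L, apply Proposition 3 to the current prices. Take an item from each of I₁,…,I_d, run the strategy, and put the items into the cells J₁,…,J_d of the leaf reached. The change in Φ is at most

$$\sum f(J_i)-\sum f(I_i)+(2L)^2/(2N).$$

Hence the number of queries plus the change in Φ is at most −1/(2L).

Therefore 0 ≤ Φ ≤ λK throughout. In particular |n_I| ≤ B − L, so the required items are always in stock. The loop ends after at most 2LλK rounds and λK queries. At that point at most L + 2BL² items remain in non-unit cells, and binary search finishes them with O(L⁴√K) comparisons. ∎

Sections 3–6 prove Proposition 3.

## 3. A hypothetical counterexample

Suppose there are counterexamples (L,f) for arbitrarily small c. All o(·) notation refers to c → 0. All constants, including those implied by O and Ω, are independent of c, L and f. Fix θ = 10⁻⁴ and assume c ≤ θ.

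Choose a cell I* maximizing (f(I) − lg|I|)·|I|^c, and put

$$m=f(I^*)-\lg|I^*|,\qquad g=1/|I^*|.$$

The maximum is at least 1/c, so m > 0 and g^c ≤ cm. Binary search gives F(I*) ≤ lg|I*| + 1. Since f is a counterexample, it follows that m ≤ 2.

For a region P ⊆ (I*)^d of positive volume, define its *excess*

$$E(P)=F(P)-\lg\operatorname{vol}(P)-dm .$$

Now rescale I* to [0,1], keeping the values of E, and write |P| for the rescaled volume. Cells become *grid intervals*, with endpoints in gℤ. Put M = √c·m and σ = 5cm/θ. Then

$$M=o(1),\qquad \sigma=o(M),\qquad g\le M^{1/c}\le M^{10}.$$

We use four properties of E.

**(E1)** The function G(P) = E(P) + lg|P| is monotone under inclusion, subadditive under products, and invariant under permutations of coordinates. If j queries split P into parts P_i, then G(P) ≤ j + max G(P_i).

**(E2)** Every interval I ⊆ [0,1] satisfies E(I) ≤ σ|I|^{−θ}.

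**(E3)** Every grid interval of length 2^j g satisfies E(I) ≤ −M.

**(E4)** We have E([0,1]) ≥ −g. For d ≤ 1/M grid intervals, each longer than g, we have ∑E(I_i) ≤ E(I₁×⋯×I_d) + g.

Property (E1) follows from the definition of F, and (E3) follows by binary search. Property (E4) holds because f is a counterexample, F(I_i) ≤ f(I_i), and 1/L ≤ g ≤ M.

For (E2), enlarge an interval of length ℓ to a grid interval. The choice of I* gives

$$E(I)\le \lg(1+2g/\ell)+m(\ell^{-c}-1).$$

Now use lg(1+x) ≤ 2x^θ/θ, then g^θ ≤ g^c ≤ cm, and finally ℓ^{−c} − 1 ≤ (c/θ)ℓ^{−θ}.

We will derive E([0,1]) ≤ −Ω(M), contradicting (E4). By (E1), passing from a region P′ to a subregion P increases E by at most lg(|P′|/|P|). We use this freely to round intervals to the grid.

### Weighted splits

To *split P with weights* e₁,…,e_N, where N = 2^j, means to divide it by j queries into parts P_i with volumes proportional to 2^{−e_i}. This can always be done by threshold queries on a single coordinate.

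**Lemma 4.** If E(P_i) ≤ e_i for all i, then E(P) is at most the average of the e_i.

*Proof.* By (E1) and the AM–GM inequality, E(P) ≤ −lg(N⁻¹∑2^{−e_i}) ≤ N⁻¹∑e_i. ∎

If the weights differ by at most Δ ≤ 1, then every part, and hence every union of parts, has 1 + O(Δ) times the volume it would have in an equal split.

### Heaps and wedges

A *heap of rank 0* is a single unknown. A heap of rank k+1 consists of two heaps of rank k, with the root of one known to be at most the root of the other.

Call (root)^{2^k} the *parameter* of a rank-k heap in [0,1]. By scaling, the region of such heaps with parameter in an interval J has volume proportional to |J|. Let E_k(J) be its excess.

For a planar set T, let E_k(T) be the excess of the region of pairs of rank-k heaps with parameters (x,y) ∈ T. That region has volume proportional to |T|. Thus (E1) and Lemma 4 apply directly to sets of parameters, and E₀ = E.

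A *wedge* is a set {(x,y) ∈ I×J : x ≤ y} of positive area, where I and J are intervals. Write W(J) = {(x,y) : 0 ≤ x ≤ y, y ∈ J} and √J = {√y : y ∈ J}. Then

$$E_{k+1}(J)=E_k\bigl(W(\sqrt J)\bigr),\qquad |W(\sqrt J)|=|J|/2. \tag{1}$$

**Lemma 5.** For all k, intervals J and wedges T,

$$E_k(J)\le 5^k\sigma|J|^{-\theta},\qquad E_k(T)\le 4\cdot5^k\sigma|T|^{-\theta}.$$

*Proof.* The first bound for k = 0 is (E2). By (1), the second bound for k implies the first for k+1. It remains to derive the second bound from the first.

Put w = 2·5^kσ, so that E_k(R) ≤ w|R|^{−θ} for rectangles R. We must show that E_k(T) ≤ φ, where φ = 2w|T|^{−θ}.

Let [a,b]×[a′,b′] be the bounding rectangle of T. The convex set T contains three of its corners, so it fills at least half of it. If φ ≥ 2, then E_k(T) ≤ 1 + φ/2 ≤ φ. This covers all sufficiently small wedges. We may therefore assume inductively that the bound holds for wedges of area at most |T|/3.

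Suppose φ < 2, and put e = 5^θφ. Cut T at some height y = s, and then cut each half vertically. Choose the cuts so that the upper-left part has weight 0.99e and the other three have weight e. Each part is a wedge with area between |T|/5 and |T|/3, so its excess is at most e.

We claim that the upper-left part is a rectangle. This is clear if s ≥ b. Otherwise, the upper half consists of R = [a,s]×[s,b′] and a piece of area at most (b′−s)²/2, while the lower half has area at most (s−a)²/2. The upper half has at most twice the area of the lower, so b′−s ≤ s−a. Hence R fills at least two thirds of the upper half and contains the upper-left part, proving the claim.

That part thus has excess at most w(|T|/5)^{−θ} = e/2. Lemma 4 gives E_k(T) ≤ 0.9975·5^θφ ≤ φ. ∎

In particular,

$$E(P)\le M^{0.99}\quad\text{for every interval or wedge }P\text{ with }|P|\ge M^{10}. \tag{2}$$

## 4. Many intervals are cheap

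Let C(b; r, r′) be the set of pairs (u,v) such that

$$E([u',v'])\le -b\quad\text{whenever }|u'-u|<r\text{ and }|v'-v|<r' .$$

Let D(s) be the set of pairs with v − u ≥ 10⁻⁴ and [u,v] ⊆ [0.35−s, 0.35+s]. The sets C(b; r, r′) ∩ D(s) used below are closed, and hence measurable.

**Lemma 6.** For some constant η > 0, the set C(ηM; ηM, ηM) ∩ D(0.003) has area at least η.

*Proof.* Choose κ = 2^j g ∈ (1/2000, 1/1000]. An interval X with length between κ(1−M/2) and κ(1−M/8) lies in a grid interval of length κ. By (E3),

$$E(X)\le -M-\lg(1-M/2)\le -M/5. \tag{3}$$

Put ψ(a,b) = (a + b + √(a²+b²))/4. For s ∈ [1/4,1/2], define a = a(s) and b = b(s) by

$$b=sa,\qquad \psi(a,b)=\kappa(1-M/4).$$

Then 10⁻⁴ < b < a < 0.002. Since a = κ(1−M/4)/ψ(1,s) and b = κ(1−M/4)/ψ(1/s,1), both have derivatives in s bounded away from zero.

For |z − 0.35| ≤ 0.001, compare x ∈ I = [z−a, z+a] with y ∈ J = [z−b, z+b]. The two outcomes have equal volume and are mirror images. We describe the outcome x ≤ y; the other is treated by the mirrored construction.

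Measure both coordinates from z−a. Cut in y so that the lower half has a fraction p of the area, and then cut each half in x. The first cut is at y_p = √((a−b)² + 4abp). Let the upper-left part be a fraction q of the upper half. For p and q near ½, this part is a rectangle of width q(a+b+y_p)/2. For p = q = ½, that width is ψ(a,b).

Give the upper-left part weight −γM and the other three parts weight 5σ, where γ ≤ 1/10 is a small positive constant. The rectangle then has width ψ(a,b) + O(γM), so (3) applies to it if γ is small enough. All four parts have area at least 10⁻⁸, so (3), (E2) and Lemma 5 justify the weights. Hence

$$E(I\times J)\le-\gamma M/4+O(\sigma).$$

Round I and J inwards to grid intervals. By (E4), one of the two has excess at most −γM/10. It follows from (E1) that, for a small constant η, one of I and J, shortened by 2ηM at each end, belongs to C(ηM; ηM, ηM).

One of these two alternatives holds for at least half of the pairs (z,s). Since a′(s) and b′(s) are bounded away from zero, the resulting intervals form a set of area Ω(1). Decrease η if necessary. ∎

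## 5. Making cheapness robust

Lemma 6 tolerates perturbations of order M, but the splits in Section 6 will move endpoints by more than that. In this section we increase the tolerance to order ρ, where

$$\rho=M^{0.9}.$$

Put τ = M^{1.05} and β = M^{0.68}. Let δ and N be powers of two with M^{0.8} ≤ δ < 2M^{0.8} and 1/M ≤ N < 2/M.

Divide [0,1] into *blocks* [p, p+δ]. Call a block *good* if, for every z ∈ [p+0.3δ, p+0.4δ], there is a grid interval H such that

- its left endpoint is within 2ρ of p,
- its midpoint is within τ of z, and
- E(H) ≥ −β.

**Lemma 7.** All but a fraction o(1) of the blocks are good. The same holds for the mirrored definition.

*Proof.* Consider a bad block, with witness z. Let J = [p′,q′] be a grid interval whose endpoints are within 2ρ of those of the block. One comparison splits J×J into two copies of the triangle p′ ≤ x ≤ y ≤ q′.

An equal split of this triangle into N horizontal slabs has cuts s_i = p′ + |J|√(i/N). Mark the index i if |(p′+s_i)/2 − z| ≤ τ/2. A fraction Ω(τ/δ) of the indices is marked, and each marked index is Ω(N).

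Split the triangle into horizontal slabs with weight −β/2 on marked indices and M^{0.99} on the others. The actual cuts are t_i = s_i + O(βδ) = s_i + o(τ). The weights of unmarked slabs are justified by (2).

A marked slab fills a fraction 1 − O(1/N) of the rectangle H×[t_{i−1},t_i], where H is [p′,t_i] rounded outwards. Since z is a witness, E(H) < −β. The slab therefore has excess at most −β + M^{0.99} + O(M) ≤ −β/2.

As βτ/δ = Θ(M^{0.93}), Lemma 4 and (E4) give E(J) ≤ −Ω(M^{0.93}). Consequently, every real interval with endpoints within ρ of those of a bad block has excess at most −M^{0.95}.

Now split [0,1] into 1/δ parts, with weight −M^{0.95} for bad blocks and M^{0.99} for good ones. The cuts move by O(M^{0.95}) < ρ, so these weights are valid. If π is the fraction of bad blocks, then

$$-g\le E([0,1])\le M^{0.99}-\pi M^{0.95}.$$

Thus π = o(1). The mirrored statement has the mirrored proof. ∎

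**Lemma 8.** Let η > 0 be a constant, let ηM ≤ r ≤ ρ, and let s ∈ {0.003, 0.012}. If C(ηM; r, ηM) ∩ D(s) has area at least η, then C(η′M; r/2, ρ) ∩ D(4s) has area at least η′, for a constant η′ > 0. The same holds with the roles of the two endpoints exchanged.

*Proof.* Write (u,t) for the points of the given set. Assume that at least half of its area has t in the left half of a block. In the other case, use the mirrored good blocks and mirrored positions within blocks.

Discard the points for which t lies in a bad block or within 2ρ of the left end of its block. The remaining set A has area at least η/3. For a number u and a block [p,p+δ], put

$$A_{u,p}=\{t\in[p,p+\delta]:(u,t)\in A\}.$$

Call (u,p) *rich* if |A_{u,p}| ≥ ηδ/6. The other pairs account for area at most η/6, so

$$\delta\sum_p|\{u:(u,p)\text{ is rich}\}|\ge\eta/6 .$$

For each rich pair, take all v with (u+v)/2 ∈ [p+0.32δ, p+0.38δ]. The resulting points (u,v) lie in D(4s) and cover area at least η/50.

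Put ξ = η²M/24. After rounding, it suffices to prove E(I) ≤ −ξ/2 for every grid interval I = [u′,v′] with |u′−u| < r and |v′−v| < 2ρ.

Since the block is good, it supplies a grid interval H with E(H) ≥ −β whose midpoint z satisfies

$$(z-u')/|I|=(1+\xi)/2+o(M).$$

This interval contains A_{u,p} and has length at most δ. Divide H into N equal pieces with midpoints s_j. Let χ_j = 1 if the j-th piece meets A_{u,p}, and χ_j = 0 otherwise. The average of the χ_j is at least η/6.

Let d = ⌈M^{−0.35}⌉. Compare each of d unknowns in I with one unknown y ∈ H, and suppose that i of them are reported to be at most y. Define

$$e_j=i\bigl(\lg(s_j-u')-\eta M\chi_j\bigr)+(d-i)\lg(v'-s_j).$$

With lg N queries, locate y among consecutive intervals H_j = [t_{j−1},t_j] that partition H with lengths proportional to 2^{−e_j}. The e_j differ by O(dδ) = o(1). Hence both endpoints of H_j equal s_j + O(dδ² + δ/N) = s_j + o(M).

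Up to the order of the coordinates, the resulting region lies in

$$[u',t_j]^{\,i}\times[t_{j-1},v']^{\,d-i}\times H_j .$$

If χ_j = 1, then E([u′,t_j]) ≤ −ηM by the definition of A. In every case, the two long intervals have excess at most O(σ) = o(M), and E(H_j) ≤ M^{0.99} = o(dM). So this box has G ≤ e_j + lg|H_j| + o(dM).

Let ē be the average of the e_j. As in Lemma 4, lg N + lg|H_j| + e_j ≤ lg|H| + ē. Using (E1) and then the concavity of lg, we obtain

$$\begin{aligned}
E(I^d\times H)&\le\max_i\,\bigl(d-d\lg|I|+\bar e\bigr)+o(dM)\\
&\le\max_i\,\bigl[\,i(\lg(1+\xi)-4\xi)+(d-i)\lg(1-\xi)\,\bigr]+o(dM)\\
&\le-d\xi+o(dM).
\end{aligned}$$

Finally, β = o(dM), so (E4) gives E(I) ≤ −ξ + o(M). The statement with the endpoints exchanged follows by reflection. ∎

Start from Lemma 6 and apply Lemma 8 first to the right endpoint and then to the left. This gives a constant η > 0 such that

$$C(\eta M;\rho,\rho/2)\cap D(0.048)\ \text{ has area at least }\eta. \tag{4}$$

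## 6. Reaching the cheap intervals

We now need to spread the endpoints of intervals evenly at resolution ρ. Locating one key of a compared pair very precisely would do this for its partner. But (E2) charges for short intervals, so only a small fraction of the keys may be located so precisely. In a tournament, the few keys near the root can supply the fine variation for all the others.

**Lemma 9.** Let η > 0 be a constant, let I = [0,v] be a grid interval with v ≥ 1/4, and let X ⊆ [10⁻⁴, ½] have measure at least η. Suppose E([0,xv]) ≤ −ηM for every x within ρ/8 of X. Then E(I) ≤ −η³M/5. The same holds with [v−xv, v] in place of [0,xv].

*Proof.* Rescale I to [0,1], reflecting it in the second case. Properties (E1) and (E2), and hence Lemma 5, persist after doubling σ.

Choose h with M^{−1/50} ≤ 2^h < 2M^{−1/50}. Let ω₀ ≤ 2^{−200} be a sufficiently small power of ½, depending only on η. Set

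$$\omega_k=\omega_0 2^{-50k},\qquad N_k=\omega_k^{-2},\qquad Q_{k,i}=[(i-1)/N_k,\ i/N_k].$$

Thus ω_h = Θ(M). Call i an *inner* index at level k if Q_{k,i} ⊆ [ω_k, 1−ω_k]. The fraction of indices that are not inner is 2ω_k.

**An auxiliary random process.** Draw independent uniform indices i_k ∈ {1,…,N_k} for 1 ≤ k ≤ h. Start with J_h = Q_{h,i_h}. For k = h−1,…,1, an independent fair coin chooses between

$$J_k=\sqrt{J_{k+1}}\qquad\text{and}\qquad J_k=\operatorname{mid}\bigl(\sqrt{J_{k+1}}\bigr)\cdot Q_{k,i_k},$$

where mid denotes the midpoint. In the second case, call level k *active*. Level h is always active.

Put Y = mid(√J₁). The process *succeeds* if all indices are inner and Y/2 is within ρ/16 of X.

**Claim A.** The process succeeds with probability at least η².

Write i_k = ⌈N_kU_k⌉ with independent uniform U_k ∈ [0,1], and condition on the coins. Unwinding the recursion gives

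$$\ln Y=\sum_{k\text{ active}}2^{-k}\ln V_k .$$

Here V_k is a power mean of the endpoints of Q_{k,i_k}, with exponent determined by the coins. In particular, V_k depends on no other index, and |ln V_k − ln U_k| ≤ ω_k whenever U_k > ω_k.

Let Y′ be obtained by replacing every V_k with U_k. Let Z be independent and uniform on [−ρ/32, ρ/32]. We bound the total variation distance between ln Y + Z and ln Y′ + Z by making the replacements one at a time, from level h downwards.

The first replacement costs O(ω_h/ρ) = o(1), because of the summand Z. For an active level k < h, let k′ be the next higher active level. The sum already contains 2^{−k′}ln U_{k′}, the negative of an exponential variable of rate 2^{k′}. Shifting that variable by t changes its law by at most 2^{k′}|t|. The replacement at level k therefore costs at most

$$\omega_k+\min\{1,\,2^{k'-k}\omega_k\}\le 2\sqrt{\omega_k}\;2^{(k'-k)/2}.$$

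Now average over the coins. Since Pr[k′−k = j] ≤ 2^{1−j}, the total distance is O(√ω₀) + o(1).

If U and U′ are independent and uniform, a fair mixture of √U and U′√U is uniform, since these have the laws of the maximum and the minimum of two uniforms. By induction, Y′ is the square root of a uniform variable. It has density 2y, so Pr[Y′/2 ∈ X] ≥ 4η². Also −ln Y′ is exponential of rate 2, so adding Z to ln Y′ changes its law by O(ρ).

It follows that Pr[Ye^Z/2 ∈ X] ≥ 4η² − O(√ω₀) − o(1). This event implies that Y/2 is within ρ/16 of X. The probability that some index is not inner is O(ω₀). Claim A follows for small ω₀.

**From the process to a deterministic strategy.** Let q_k(J*) be the success probability of the process started at J_k = J*, with only the indices below level k required to be inner.

Call J = [s,t] *regular at level k* if

$$s\ge\omega_k^3,\qquad t/s\le1+2\omega_k,\qquad |J|\ge2^{k-h}\omega_h^4 .$$

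Call two intervals *close* if the natural logarithms of their corresponding endpoints differ by at most M^{0.92}. Define

$$b_k=5\cdot1.1^k,\qquad a_1=0,\qquad a_{k+1}=2a_k+b_k\omega_k^{-4\theta}.$$

Since ω_k^{−4θ} = O(2^{0.02k}), we have a_k = O(2^k).

**Claim B.** If 1 ≤ k ≤ h and J is regular at level k and close to J*, then

$$E_k(J)\le\sigma\bigl(a_k+b_k|J|^{-\theta}\bigr)-2^{k-2}\eta M\,q_k(J^*).$$

Every part in the splits below has measure at least M^{10}. Every weight has absolute value O(5^hM^{1−10θ}) = O(M^{0.95}). So each split agrees with an equal split up to factors 1 + O(M^{0.95}).

*Base case.* Let k = 1. If q₁(J*) = 0, use Lemma 5. Otherwise q₁(J*) = 1. Split W(√J) vertically into two parts, with weights e − ηM on the left and e on the right, where e = 5σ|J|^{−θ}.

Lemma 5 justifies the right weight. The left part is a rectangle [0,x]×√J with x = (1+O(M))·mid(√J)/2. This x is within ρ/16 + O(M^{0.92}) < ρ/8 of X. The hypothesis of the lemma and (E2) therefore justify the left weight. Lemma 4 gives the claim.

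*Inductive step.* Let J be regular at level k+1 and close to J*. Put I_i* = mid(√J*)·Q_{k,i}. Split W(√J) vertically into N_k parts. For inner i use the weight

$$e_i=\sigma\bigl(a_{k+1}+2^\theta b_k|J|^{-\theta}\bigr)-2^{k-2}\eta M\bigl(q_k(\sqrt{J^*})+q_k(I_i^*)\bigr).$$

For the other indices use e_i = 4·5^kσ(|J|/(4N_k))^{−θ}, which is valid by Lemma 5.

To justify the inner weights, write √J = [y₀,y₁], with midpoint ȳ. The rectangle [0,y₀]×√J fills a fraction y₀/ȳ ≥ 1 − ω_{k+1} of the wedge. The parts to the right of any inner part fill a fraction at least ω_k/2 > ω_{k+1}. Thus each inner part is a rectangle I_i×√J. The endpoints and the length of I_i are 1 + O(M^{0.95}) times those of ȳ·Q_{k,i}.

We have ȳ ≥ y₀ ≥ ω_{k+1}^{3/2} ≥ 2ω_k². Hence I_i is regular at level k and has length at least ω_k⁴. The interval √J is also regular at level k, and has length at least |J|/2.

Taking square roots halves logarithmic distances. So √J is close to √J*, and I_i is close to I_i*. The inductive hypothesis for these two intervals, together with subadditivity, gives E_k(I_i×√J) ≤ e_i.

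Now apply Lemma 4 and (1). The indices that are not inner contribute at most 0.01σ|J|^{−θ} to the average, and 2^θb_k + 0.01 ≤ b_{k+1}. By definition,

$$q_{k+1}(J^*)=\frac1{2N_k}\sum_{i\text{ inner}}\bigl(q_k(\sqrt{J^*})+q_k(I_i^*)\bigr).$$

This proves Claim B.

**The tournament.** A tournament on 2^h unknowns uses 2^h − 1 comparisons and splits the cube into congruent copies of the rank-h heap region. Hence E(I^{2^h}) ≤ E_h([0,1]).

Split the parameter range [0,1] into N_h parts. Give an inner index i the weight

$$\sigma(a_h+b_h\omega_h^{-4\theta})-2^{h-2}\eta M\,q_h(Q_{h,i}),$$

and give every other index the weight 5^hσ(2N_h)^θ. The inner parts are regular at level h and close to the corresponding Q_{h,i}, so Claim B and Lemma 5 justify these weights. By Lemma 4 and Claim A,

$$E(I^{2^h})\le O(2^h\sigma)-2^{h-2}\eta^3M .$$

Since σ = o(M), property (E4) gives E(I) ≤ −η³M/5. ∎

### Completion of the proof of Proposition 3

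Let A be the set in (4). Both coordinates of its points lie in [0.3,0.4]. Let V be the set of v whose section A_v = {u : (u,v) ∈ A} has measure at least η. By Fubini's theorem, |V| ≥ η.

Take v ∈ V and a grid point v′ with |v′−v| < ρ/2. Apply the reflected form of Lemma 9 to [0,v′], with X = {(v′−u)/v′ : u ∈ A_v}. This gives E([0,v′]) ≤ −η³M/5. After rounding, E([0,x]) ≤ −η³M/6 for every real x within ρ/8 of V.

Apply Lemma 9 once more, now to [0,1], with X = V and with η³/6 in place of η. We obtain E([0,1]) ≤ −Ω(M), which contradicts E([0,1]) ≥ −g ≥ −M^{10}.

This proves Proposition 3, and with it Theorems 1 and 2. ∎

## 7. Running time

**Proposition 10.** For every η > 0, there are ε > 0 and a deterministic word-RAM algorithm that sorts with lg n! + O(n^{1−ε}) comparisons in time O(n^{1+η}).

*Proof.* Call a strategy *plain* if it has the following form. It starts either from a box I^d×H, comparing each of the first d ≥ 0 unknowns with the last to form a star, or from a box I^{2^k}, playing a tournament for the maximum or the minimum. It then treats each connected component separately, as follows.

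- In a star, it makes threshold queries on the centre and then drops all edges.
- In a heap, including a single edge, it makes threshold queries on the roots of the two constituent heaps and then drops the edge between them.
- On a single unknown, it makes threshold queries and then assigns a cell.

When an edge is dropped, the unknowns keep the bounds that it implied.

Every strategy constructed in Sections 3–6 is plain. The contradiction therefore only requires that no plain strategy satisfy the conclusion of Proposition 3. So the proposition holds with a plain strategy.

Since all items have half-integer values, the thresholds can be rounded to integers. The state of a component is then described by O(1) integers of size O(L): its shape, its base interval, and the ranges of at most two vertices. Every informative threshold query shrinks a range, and dropping edges shrinks the component. Dynamic programming thus finds an optimal plain strategy for every starting box in time L^{O(1)}. All prices in Section 2 are multiples of 1/(4L³) with O(log n) bits.

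A batch has at most 2LλK rounds, and L = O(n^α). Locating all batches therefore takes time n^{1+O(α)}. With the sorted keys kept in a balanced order-statistics tree, the insertions take O(n log² n) further time. Choose α small enough in terms of η, and take ε = αc. ∎

The true order of S(n) − lg n! remains open. Theorem 1 rules out every lower bound of the form n^{1−o(1)}.
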